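# The invariant line fields problem for meromorphic functions and maps of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a meromorphic function with finitely many singular values or, more generally, a map of finite type in the sense of Epstein. We prove that $f$ has no invariant line field on its Julia set, unless it is a Lattès map or a torus endomorphism. Infinitely many singular values are allowed if they accumulate only in attracting basins. As an application, hyperbolicity is dense in the parameter space of every transcendental meromorphic function with finitely many singular values.

## Introduction and main statement

Makienko [Mak] used the Ruelle operator to derive instability and absence of line fields from summability of critical orbits. Astorg [As] carried this over to maps of finite type. Here we solve the line fields problem for these maps, with no assumption on the singular orbits.

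Let $X$ be a compact Riemann surface and $W\subset X$ a non-empty open set. Let $f:W\to X$ be holomorphic, nowhere locally constant, and not an automorphism. The singular set $S(f)$ is the smallest closed set over whose complement $f$ is a covering. The Fatou set consists of the points near which the iterates are defined and normal, and the points that eventually land outside $\overline W$. Its complement is the Julia set $J$.

**Definition.** The map $f$ is *admissible* if the following hold.

1. It has the Ahlfors islands property. That is, there is $k$ such that, given $k$ Jordan domains with disjoint closures and a domain $U$ meeting $\partial W$, each component of $U\cap W$ has a subdomain mapped conformally onto one of them.
2. Every accumulation point of $S(f)$ lies in the basin of an attracting cycle.

Condition 1 holds for all rational maps and all transcendental meromorphic functions. A map is of *finite type* if $S(f)$ is finite and $f$ has no removable isolated singularities. These maps are admissible [Ep]. They include maps with natural boundaries, such as the horn maps of parabolic implosion.

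**Definition.** An *invariant line field on $J$* is a measurable Beltrami differential $\mu$ with $f^*\mu=\mu$ on $W$, such that $|\mu|=1$ on a subset of $J\cap W$ of positive area and $\mu=0$ elsewhere.

**Theorem A.** *An admissible map with an invariant line field on its Julia set is a Lattès map or an affine endomorphism of a torus.*

Some restriction on $S(f)$ is necessary [EL1]. For the conjecture in the rational and entire cases see [MS] and [BeR]. Earlier results need one of the following:

- summability [Mak], [Le], [As];
- non-recurrence [RvS];
- control of renormalizations [Mc];
- restriction to the conical set [MR] or the escaping set [Re].

**Corollary A.** *Let $f$ be admissible and not one of these exceptions. Let $\phi$ be an integrable quadratic differential supported on the points of $J$ that never leave $W$. Then the averages $\frac1n\sum_{k<n}f_*^k\phi$ under the Ruelle operator tend to $0$ in $L^1$.*

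Indeed, by the Hahn–Banach theorem and Theorem A, the range of $\mathrm{id}-f_*$ is dense in the space of such $\phi$.

**Definition.** For a transcendental meromorphic function $g$ with $S(g)$ finite, let $M_g$ be the space of meromorphic functions $\varphi\circ g\circ\psi^{-1}$, where $\varphi$ and $\psi$ are quasiconformal homeomorphisms of $\overline{\mathbb C}$ and $\mathbb C$ (compare [EL2]). A function is *hyperbolic* if all its singular values are attracted to attracting cycles.

**Theorem B.** *Hyperbolic functions are dense in every space $M_g$. They are also dense in the family $\lambda\tan z$, $\lambda\in\mathbb C^*$.*

Magnifying a line field at a density point goes back to Sullivan [Su] and McMullen [Mc]. The comparison of hyperbolic areas is the tool of Ye's proof of the no wandering domains theorem [Ye]; see also [PRW]. Lemma 5 uses the gluing construction of Douady, Ghys and Yoccoz.

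## Proof of Theorem A

Suppose that $f$ is not one of the exceptions and has an invariant line field $\mu$. We first show that no iterate is close to the identity where $\mu$ is almost constant (Proposition 10). We then deduce that iterates do not degenerate near a density point (Proposition 14), which gives a contradiction.

We use three known facts about maps with the islands property. For the first two see [Ep], or [Be] for meromorphic functions.

- **(F1)** Repelling cycles are dense in $J$. Hence no sequence $f^q$ with $q\to\infty$ is normal near a point of $J$.
- **(F2)** $J$ contains a uniformly perfect hyperbolic Cantor set whose preimages are dense in $J$. (Take the orbit of the limit set of two inverse branches.)
- **(F3)** Suppose an invariant line field is the pullback of a constant one by a univalent map on an open set meeting $J$. Then $f$ is a Lattès map, a torus endomorphism, a power map or, up to sign, a Chebyshev polynomial [MR]. For meromorphic functions see also [RvS, Theorem 6.1].

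Fix a conformal metric on $X$. Choose a compact forward invariant set $T$ in the attracting basins such that $V=S(f)\setminus T$ is finite. We take $T$ to be a finite union of non-degenerate continua, possibly empty.

Fix a small $\delta=\delta(f)>0$, much smaller than $\operatorname{dist}(T,J)$ and the distances between points of $V$. We may assume that $f$ is not injective off any set of diameter $\delta$. So if $f^{j+1}$ is univalent on a domain, then $f^j$ omits a set of definite size there and the Koebe theorem applies to it.

Limits are taken along a fixed free ultrafilter. We omit the index, and statements about a sequence refer to almost all indices. Small discs are viewed in local charts and rescaled affinely. We write $\mathbb D_r=D(0,r)$.

A sequence of shrinking discs is *flat* if, after rescaling, $\mu$ converges in measure to a constant of modulus one. Points $z$ are *flat below $r$* if every sequence $D(z,r')$ with $r'\le r$ is flat. By the maximal inequality, flat discs contain non-periodic Julia points that are flat at all smaller scales and converge to any prescribed interior point.

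Call $w\mapsto aw+b$ *real-affine* if $a\in\mathbb R^*$. The invariance of $\mu$ and (F3) give two principles.

- **(A)** A non-constant limit of branches of $f^{-j}\circ f^i$ between flat discs with the same constant is real-affine.
- **(B)** Iterates defined on flat discs cannot converge to a non-constant map into $X$.

### Hyperbolic area

**Lemma 1.** *Let $\gamma$ be a Jordan curve such that the sets $f^j(\gamma)$, $0\le j\le k$, have diameter less than $\delta$ and distance more than $10\delta$ from $T$. Then $f^k$ is defined on the small disc $D$ bounded by $\gamma$, and $\operatorname{diam}f^k(D)\le2\operatorname{diam}f^k(\gamma)$.*

*Proof.* Assume the statement for $j$. Enclose $f^{j+1}(\gamma)$ in a small round disc $\Delta$. It contains at most one singular value, so the component of $f^{-1}(\Delta)$ containing $f^j(\gamma)$ is simply connected. The complement of this component is connected, has definite diameter and misses $\partial f^j(D)$. Hence it misses $f^j(D)$. ∎

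Let $\rho_\Sigma$ be the hyperbolic metric of an open set $\Sigma\subset X$. Let $U(d)$ be the value of $\log(\rho_{\mathbb D^*}/\rho_{\mathbb D})$ at hyperbolic distance $d$ from $0$. Then $U(0+)=\infty$, and $U(d)\le Ce^{-2d}$ for $d\ge1$.

**Lemma 2.** *For a finite set $P$, put $u=\log(\rho_{\Sigma\setminus P}/\rho_\Sigma)$ and $\sigma=\rho_{\Sigma\setminus P}^2-\rho_\Sigma^2$.*

1. *$\Delta u\le\sigma$, $\ 2u\rho_\Sigma^2\le\sigma$, and $\int\sigma\le2\pi\#P$.*
2. *The function $u$ decreases when $\Sigma$ decreases.*
3. *$U(d(y,P))\le u(y)\le\sum U(d(\tilde y,\tilde p))$, summed over all lifts of $P$ to the universal cover.*
4. *If $u(y)\le M$, then $u\le C(M)u(y)$ on a hyperbolic ball of radius $c(M)$ about $y$.*

*Proof.* Off $P$ we have $\Delta u=\sigma=(e^{2u}-1)\rho_\Sigma^2$, and $u$ has positive logarithmic poles on $P\cap\Sigma$. If $X\setminus\Sigma$ is finite, the integral bound is the Gauss–Bonnet formula. In general, approximate $X\setminus\Sigma$ by finite sets and use Fatou's lemma.

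Statement 2 is an inequality of Solynin. For $\Sigma'\subset\Sigma$, the metric $e^u\rho_{\Sigma'}$ is complete on $\Sigma'\setminus P$ with curvature at least $-1$. It therefore dominates $\rho_{\Sigma'\setminus P}$.

For 3, remove the lifts of $P$ from the disc one at a time and use 2.

In 4, the distance $d(y,P)$ is bounded below by 3, and $u\le\log\coth(d(\cdot,P)/2)$ by the Schwarz lemma. So near $y$ the function $u$ solves a linear equation with bounded coefficients, and Harnack's inequality applies. ∎

### Iterates close to the identity

This subsection applies to every admissible map and does not use $\mu$.

**Lemma 3.** *Let $0<a,b<q$. Suppose that, after rescaling, $f^a,f^b,f^q$ converge on $\mathbb C$ to translations by $\alpha,\beta,0$. Then $\alpha$ and $\beta$ are linearly dependent over $\mathbb R$.*

*Proof.* By Koebe, the maps $f^j$ with $j<q$ are asymptotically affine and have small images. Fix a large $R$. The sets $f^j(\mathbb D_R)$ do not cover $X$, since otherwise $f^q$ would be a self-map of $X$ close to the identity.

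Take $y$ outside them, and $j<q$ with $f^j(0)$ nearest to $y$. The orbit points with indices $j\pm a$ and $j\pm b$ modulo $q$ are $f^j(\pm\alpha+o(1))$ and $f^j(\pm\beta+o(1))$. If $\alpha,\beta$ were independent, one of them would be nearer to $y$. ∎

**Definition.** Given $p$, put $\ell(x)=\min_{0<j<p}\operatorname{dist}(x,f^jx)$. The disc $D(x,r)$ is an *$\eta$-disc of period $p$* if $r\le\min(\ell(x),\delta)$ and $f^p$ moves its points by at most $\eta r$.

**Lemma 4.** *Take $\eta$-discs with $\eta\to0$, rescaled to $\mathbb D$. Then $f^p\to\mathrm{id}$ locally uniformly on $\mathbb C$. The maps $f^j$, $0\le j<p$, with $f^j(0)$ bounded converge to distinct Euclidean isometries, and these form a discrete cyclic group.*

*The same holds if $f$ varies with $\#V$ bounded, provided $p$ grows fast enough in terms of the maps.*

*Proof. Step 1.* Fix $f$, and let $\eta$ be small. We claim that if $\eta\to0$ or $p\to\infty$, then the sets $f^j(\mathbb D_{1/2})$, $j\le p$, have diameters tending to $0$ and stay $20\delta$ away from $T$.

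If one of them has definite size, then $f^p$ has a non-constant limit on it. For bounded $p$ this gives $f^p=\mathrm{id}$ on an open set, which is impossible. For $p\to\infty$, the disc lies in a rotation domain. Its centre then returns to it in bounded time, contrary to $r\le\ell(x)$. Near $T$, attraction prevents $f^p$ from being close to the identity. This proves the claim.

When $f$ varies, we take $p$ so large that these diameters are $o(\delta(f))$.

*Step 2.* For a small fixed $c$, the sets $f^i(\mathbb D_c)$ and $f^j(\mathbb D_c)$ are disjoint whenever $0<j-i<p$ and $j\le2p$. Otherwise there is $0<l<p$ such that both $f^l$ and $f^{p-l}$ send a point near $0$ to a point near $0$, with derivatives whose product is near $1$. By Koebe, the one with the smaller derivative sends $0$ into $\mathbb D$, a contradiction.

Move the base point to the $f^j(0)$, $j<p$, with the smallest derivative $|(f^j)'(0)|$. It suffices to prove $f^p\to\mathrm{id}$ there, since $f^{p-j}$ transports the conclusion back. The orbit points now converge to a discrete set $O\subset\mathbb C$.

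*Step 3.* Let $\Omega\ni0$ be the largest domain on which $f^p\to\mathrm{id}$ locally uniformly. Suppose $\mathbb C\setminus\Omega$ is not polar. Let $D$ be a large disc with small discs about the points of $O\setminus\{0\}$ removed. We can choose $D$ so that Brownian motion from $0$ reaches $\partial\Omega$ inside $D$ with positive probability.

Put $C_i=f^i(\mathbb D_{c'})$ for $1\le i\le p$. If $c'$ is small, then $f^j$ maps compact subsets of $\Omega\cap\overline D$ off $C_i$ for $i\ne j$. Indeed, $f^{p-j}$ would carry a common point close to both $\overline D$ and $O\setminus\{0\}$.

Fix three points of $\mathbb D_{c'}$. Let $\Sigma$ be the complement of $T$ and of the first $p$ points of their orbits. Apply Lemma 2, with $P$ consisting of $V$ and the next point of each of the three orbits. Then $f$ covers $\Sigma\setminus P$ by a subset of $\Sigma$. So its inverse branches expand $\rho_\Sigma$ by at most $e^u$.

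Take a large domain $\Omega'\Subset\Omega$. Start Brownian motion uniformly in $\mathbb D_{c'}$, and let $y$ be its exit point from $\Omega'\cap D$. Let $\gamma$ be the Green function of this set averaged over the starting point. Put $\gamma_j=\gamma\circ f^{-j}$ on $f^j(\Omega'\cap D)$ and $\gamma_j=0$ elsewhere. The punctures of $\Sigma$ are removable for $u$, so Green's formula gives
$$\mathbb E\sum_{j=1}^pu(f^jy)\le C\sum_{j=1}^p\int_{\mathbb D_{c'}}u\circ f^j+C\int\Big(\sum_{j=1}^p\gamma_j\Big)\sigma .$$

The sets $C_j$ are disjoint and each contains three punctures. So the first term is at most $C\int u\rho_\Sigma^2$. The function $\sum\gamma_j$ is subharmonic off $\bigcup \overline{C_j}$ and equals $\gamma_j$ on $C_j$. Hence it is at most $\sup\gamma$. By Lemma 2, the expectation is bounded independently of $\Omega'$.

Thus there are points $y\in\Omega\cap\overline D$, arbitrarily near $\partial\Omega$, with $\sum u(f^jy)\le M$ for a fixed $M$. By Lemma 2(4), a hyperbolic ball of definite radius about $f^p(y)$ pulls back along the orbit with bounded expansion and without meeting $P$. So $f^{-p}$ is defined and bounded on a Euclidean disc of definite radius about $f^p(y)$. It tends to the identity near the centre, hence on the whole disc. This contradicts the maximality of $\Omega$.

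Therefore $\mathbb C\setminus\Omega$ is polar, and each of its points is surrounded by a curve in $\Omega$. Koebe, Lemma 1 and the maximum principle give $\Omega=\mathbb C$.

*Step 4.* Let $f^j(0)$ be bounded. Then $f^j$ and $f^{p-j}$ are asymptotically affine and inverse to each other. Suppose one of them, say $f^j$, tends to a contraction or a constant. It then has an attracting fixed point, which is also fixed by $f^p$. The multiplier of $f^p$ there has modulus $|(f^j)'|^{p/j}$, contrary to $f^p\to\mathrm{id}$.

So the limits are isometries. They form an abelian group in which every $j\neq0$ moves $0$ by at least $1$. By Lemma 3 this group is cyclic. ∎

**Lemma 5.** *There are $\eta_0,c,C>0$ with the following property. Every $\eta_0/2$-disc $D(x,r)$ of period $p$ determines a surface $Z$, a local biholomorphism $\pi$ from a neighbourhood of $x$ to $Z$, and a holomorphic map $h=\mathrm{id}+E$ on the $2$-neighbourhood of $Z$ with $\pi\circ f^p=h\circ\pi$. The surface $Z$ is a disc of radius at most $11$, or a cylinder $\{y_-<\operatorname{Im}\zeta<y_+\}/\mathbb Z$, possibly infinite. Moreover:*

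1. *$|E|,|E'|<10^{-6}$ and $|E''|\le\omega:=e^{-\operatorname{dist}(\cdot,\partial Z)}$, while $|E|\ge c$ on $\partial Z$.*
2. *On a cylinder, $\log\max_{\operatorname{Im}\zeta=y}|E|$ is $C$-Lipschitz in $y$.*
3. *Along orbits in $Z$, the map $h^n$ is induced by an iterate $f^q$ with $q\ge(n-1)p/2$.*

*Suppose $r=\ell(x)$ and $g=f^a$, $0<a<p$, moves $x$ by at most $1.1\,\ell(x)$. Then $Z$ is a cylinder and $\pi$ is the quotient by $g$. For $p\ge p_0(f)$, the constants depend only on $\#V$.*

*Proof.* Choose $\eta_0$ so that the conclusions of Lemma 4 hold, with small error and on a large disc, for all $\eta_0$-discs. Now increase $r$.

Suppose the displacement reaches $\eta_0r$ while $r\le\ell(x)$. Rescale this disc to $\mathbb D$. Then $E$ is small on $\mathbb D_{20}$ and has supremum about $\eta_0$ on $\mathbb D$. By compactness, $|E|\ge c$ on some circle of radius between $10$ and $11$. Let $Z$ be its interior.

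Otherwise $D(x,\ell(x))$ is an $\eta_0$-disc. Then $g$ is close to a generator of the group in Lemma 4, which is a translation or a rotation by $\pm2\pi/k$. At a point $y$, embed the affine map tangent to $g$ in a flow, continuously in $y$. Let $\beta_y$ be the flow arc from $y$ to $g(y)$.

Move $y$ from $x$ in both directions orthogonally to $\beta_y$, for as long as $D(y,\ell(y))$ is an $\eta_0$-disc. The map $g$ stays close to such a generator, because the continuous ratio $\operatorname{dist}(y,gy)/\ell(y)$ is always either near $1$ or at least $1.4$.

The arcs $\beta_y$ sweep out an immersed strip. Gluing its sides by $g$ gives an annulus that is locally close to $\mathbb C/\mathbb Z$. Since $f^p$ commutes with $g$, it descends to the annulus. By Lemma 4 the construction extends far beyond each stopping point, and near such a point $\sup|E|$ is bounded below. Uniformize, and choose boundary circles as before, between $10$ and $11$ units beyond the stopping points.

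The Fourier expansion of $E$ gives the bound on $E''$. The function in 2 is convex and bounded above, and its slope at a finite end is bounded by compactness. This proves 2. Each step of $h$ is represented by $f^p$, $f^{p+a}$ or $f^{p-a}$, and the last cannot occur twice in succession. This proves 3. ∎

Call $|E(\zeta)|$ the *step* at $\zeta$. Fix a small $\kappa>0$. An orbit $\zeta_0,\dots,\zeta_n$ of $h$ is *controlled* if $\sum_{m<n}\omega(\zeta_m)|E(\zeta_m)|^2\le\kappa$.

**Lemma 6.**

1. *A controlled orbit stays in $Z$. The map $h^n$ is defined within $100$ steps of $\zeta_0$, and its derivative there is within one percent of $E(\zeta_n)/E(\zeta_0)$. The same holds with $2\kappa$ in place of $\kappa$.*
2. *There is $N_0$ with the following property. Among any $N_0$ projections of Julia points, more than five steps apart, one has a controlled orbit that comes within $0.7$ steps of one of them at a positive time.*

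*Proof.* Crossing $\partial Z$ requires a step of size at least $c/2$, which is excluded for small $\kappa$. The function
$$\log\frac{(h(\zeta)-h(\zeta'))^2}{(\zeta-\zeta')^2h'(\zeta)h'(\zeta')}$$
is symmetric, vanishes on the diagonal and is $O(\omega)$ near it. Hence it is $O(\omega|\zeta-\zeta'|^2)$. Taking $\zeta'=h(\zeta)$ shows that $h$ preserves $h'\,d\zeta^2/E^2$ up to a factor $1+O(\omega|E|^2)$. Induction on $n$ gives 1.

An orbit that is controlled forever comes from the Fatou set, by 1, Lemma 5(3) and (F1). So each orbit in 2 has a last controlled point, and up to and including that point $\sum\omega|E|^2>\kappa$.

Since $\int\omega\le C$, the discs of radius a quarter step about all these orbit points cannot be disjoint when $N_0$ is large. Take two that meet. Pull them back, using 1 and the injectivity of $h$, until one of them is centred at a starting point. ∎

Put $C_0=20N_0+100$.

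**Lemma 7.** *Let $I$ be a segment in the domain of $\pi$. Suppose that, within $10|e|$ of $I$, the function $f^p-\mathrm{id}$ is within one percent of a constant $e$, and that $I$ makes an angle of at least $60^\circ$ with $\mathbb Re$. Let $\alpha$ be the projection of the straight step from one end of $I$. Suppose that*
$$\Gamma=\alpha\cup h\alpha\cup\dots\cup h^{n-1}\alpha\cup\pi(I)$$
*is a Jordan curve in $Z$ and that $h^n\alpha$ is almost straight. Suppose finally that $J$ is $|e|/10$-dense within $C_0|e|$ of one of the ends of $I$. Then $|I|\le C_0|e|$.*

*Proof.* View $Z$ as a plane domain, and let $\chi$ be the winding number of $\Gamma$. It takes only two values. The cycle $h\Gamma-\Gamma$ bounds the projection $R$ of the quadrilateral between $I$ and $f^p(I)$. Thus $\chi(\zeta)-\chi(h\zeta)$ has constant sign, and it is non-zero when $h\zeta\in R$. So an orbit in $Z$ that avoids $\Gamma$ visits $R$ at most once.

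If $|I|>C_0|e|$, choose $N_0$ Julia points in $R$, ten steps from each other and from the ends. By Lemma 6(2), one of their orbits passes through $R$ again. A small perturbation makes it avoid $\Gamma$, a contradiction. ∎

Put $\eta_1=\min(\eta_0/10,\,1/(100C_0))$.

**Corollary 8.** *Let $0<a<q$ and $|e'|\le\eta_1$. In a rescaled coordinate, suppose that:*

- *on $\mathbb D_{10}$, the functions $f^a-\mathrm{id}$ and $f^q-\mathrm{id}$ equal $1$ and $e'$ up to relative error $10^{-3}$;*
- *$|f^j(0)|\ge0.95$ for $0<j<q$;*
- *$J$ is $|e'|/10$-dense in $D(0,C_0|e'|)$.*

*Then the local two-sided $f^q$-orbit of $f^a(0)$ passes within $C_0|e'|$ of $0$. In particular, $e'$ makes an angle less than $1/20$ with $\mathbb R$.*

*Proof.* Use the cylinder of Lemma 5 for $p=q$ and $g=f^a$. Follow the orbit from $f^a(0)$ to its point nearest to $0$, and let $I$ join that point to $0$. If $|I|>C_0|e'|$, the two legs are almost straight and almost perpendicular. So they project to a Jordan curve, and Lemma 7 gives a contradiction. ∎

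### Absence of small translations

For Corollary 8 we use the constants valid for large periods, which depend only on $\#V$. Fix constants $1/\eta_1\ll C_1\ll K_1\ll K$.

**Definition.** Let $0<a<q$. Put $g=f^a$, $h=f^q$, $e=g(z)-z$ and $e'=h(z)-z$. We call $(a,q)$ a *pair at $z$* if the following hold.

- **(P1)** On $D(z,K|e|)$ the map $h$ is univalent, and $|g-\mathrm{id}-e|\le|e|/100$.
- **(P2)** $|\operatorname{Re}(e'/e)|\le0.55$ and $|e'/e|\le C_1$.
- **(P3)** If $0<j<q$ and $|f^j(z)-z|<K_1|e|$, then $j=la+mq$ with $|l|\le3K_1$.

In (P3), the inequality $0<j<q$ forces $l\ne0$ and $|m|\le|l|$.

**Lemma 9.** *Take pairs $(a,q)$ with $q\to\infty$, at non-periodic points $z$ that are flat below $K|e|$. Then $|e'|\le0.56|e|$, and $e'$ makes an angle less than $1/20$ with $\mathbb Re$.*

*There is $N$ with $N|e'|\le1.4|e|$ such that, for one choice of sign, $q'=Nq\pm a$ exceeds $q$ and $(q,q')$ is a pair at $z$. The maps $h^m$, $m\le N$, have derivative within one percent of $1$ on $D(z,10|e|)$.*

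*Proof.* Normalize $z=0$ and $e=1$. By Koebe, commutation and (A), the maps $g$ and $h$ converge on $\mathbb D_K$ to commuting real-affine maps. We claim that
$$(h-\mathrm{id})/e'-(g-\mathrm{id})\to0\quad\text{locally uniformly on }\mathbb D_K.\tag{1}$$

If $e'\not\to0$, this follows from commutation. If $e'\to0$, then $h\to\mathrm{id}$. By (P3), Lemmas 4 and 5 apply with period $q$ and the given $g$, and $g$ tends to a translation. By Lemma 5(2), the function $h-\mathrm{id}$, divided by its maximum on $\mathbb D_2$, has a non-zero $1$-periodic limit $\xi$. Suitable powers of $h$ converge to the local flow of $\xi$. By (A), $\xi$ is affine, hence constant. This proves (1).

In particular, on any disc whose radius is bounded in terms of $K_1$, the maps $g$ and $h$ are translations up to a relative error that is small when $K$ is large.

*The angle.* If $|e'|\le\eta_1$, Corollary 8 gives the bound on the angle. Suppose $|e'|>\eta_1$ and the angle is at least $1/20$. Let $\mathcal L$ be the orientation-preserving real-linear map that fixes $1$ and sends $\lim e'$ to $\pm i\eta_1/2$. Its distortion is bounded in terms of $\eta_1$ and $C_1$.

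Conjugate $f$ by a quasiconformal map with coefficient $t\mu$, choosing $t$ so that the rescalings of this map converge to $\mathcal L$. We get a fixed admissible map with the same $\#V$. It satisfies the hypotheses of Corollary 8; the second one follows from (P3), because $K_1$ is large. But its two displacements are almost perpendicular, a contradiction. With (P2) we also get $|e'|\le0.56$.

*The next pair.* Choose $k=h^{\pm N}\circ g$ with $|\operatorname{Re}(k(0)/e')|\le0.51$. Then $N\ge2$ and $N|e'|\le1.4$. Also $|k(0)|\le C_1|e'|/2$. This follows from Corollary 8 if $|e'|\le\eta_1$, and is trivial otherwise.

One of $k^{\pm1}$ equals $f^{q'}$ with $q'=Nq\pm a$. By (1) it is univalent on $\mathbb D_{0.7K}$, with derivative $1+O(1/K)$. By (1) and the Schwarz lemma, $|h-\mathrm{id}-e'|<|e'|/100$ on $\mathbb D_{0.56K}$. This gives (P1) and (P2) for $(q,q')$.

For (P3), let $0<j<q'$ and $|f^j(0)|<K_1|e'|$. Write $j=nq+i$ with $0\le i<q$ and $n\le N$. If $i>0$, then $f^i$ is univalent, commutes with $g$ and sends $h^n(0)$ to $f^j(0)$. So it is almost a translation, $|f^i(0)|<K_1$, and the old condition (P3) applies to $i$.

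In either case $j=lq+mq'$ with $|m|\le3K_1$, $|l|=O(K_1N)$ and $|m|\le|l|$. Hence $f^j(0)=le'+mf^{q'}(0)$ up to an error $|le'|/20$. Its modulus is at least $0.4|le'|$, so $|l|\le3K_1$. ∎

Since Lemma 9 holds for every such sequence, it can be iterated indefinitely at almost every index.

**Proposition 10.** *There are no flat discs on which, after rescaling, iterates $f^p$ with $p\ge1$ converge to the identity.*

*Proof. Step 1: normalization.* Suppose there are. Choose a non-periodic point $z$, flat at all smaller scales, near the centre. Replace $p$ by the time $0<j\le p$ at which $f^j(z)$ is nearest to $z$. By Koebe and commutation with the old $f^p$, its derivative at $z$ tends to $1$.

After rescaling, $z=0$, the maps $f^p$ converge to $w+1$ on $\mathbb C$, and $\ell(0)\ge1$. Also $\mu$ converges to a constant on $\mathbb C$. If $\ell(0)$ is bounded, put $q=p$ and go to Step 3.

*Step 2: a second return.* Suppose $\ell(0)\to\infty$. Apply Lemma 5; the map $\pi$ is asymptotically affine on compact sets. Choose Julia points $w_l\to10li$, $l\in\mathbb Z$. By Lemma 6(2), for all but at most $N_0$ indices $l$, the controlled orbit of $\pi(w_l)$ returns to a bounded distance from $w_l$ at a time tending to infinity.

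For such an $l$, take the closest return up to that time. Boundedly many extra steps may be added, since they change the controlling sum by $o(1)$. Suppose this return is at distance more than $C_0+1$. Then the segment $I$ joining it to $w_l$ is almost vertical.

The curve $\Gamma$ of Lemma 7 is simple. Indeed, a crossing gives either a closer return, or two orbit points with distant indices within three steps of each other. The latter pull back to a closer return by Lemma 6(1). So Lemma 7 gives a contradiction, and the return is within $C_0+1$.

Take a long interval of such indices, and let $n$ be the least of their return times. All these orbits are controlled up to time $n$. By Lemma 6(1), applied from one disc to the next, $h^n$ is close to a translation on a long vertical strip. It is induced by $f^q$ with $q/p\to\infty$. Commutation with $f^p$ extends $f^q$ univalently to the right.

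Let the length of the interval grow slowly, and recentre. Now $f^q$ is univalent on discs exhausting $\mathbb C$. By (A) and commutation it is asymptotic to a translation, and $|f^q(0)|\le C_0+2$. Replace $q$ by the first positive time with $|f^q(0)|\le C_0+2$ that is not among $p,2p,\dots,(C_0+3)p$. Then $q>p$, because $\ell(0)\to\infty$.

*Step 3: a pair.* Call a sequence of times $0<j\le q$ a *return* if $f^j(0)$ is bounded. By Koebe and commutation with $f^p$, the maps $f^j$ then converge to a translation by some $\tau(j)$. Let $\mathcal G$ be the group of sequences generated by the returns. Then $\tau$ extends to a homomorphism on $\mathcal G$, and $f^j\to w+\tau(j)$ for every positive $j\in\mathcal G$.

By construction, $|\tau(j)|\ge1$ for returns $j<q$, and some return is not a multiple of $p$. Hence $\mathcal G$ is not cyclic. We claim that it has a basis $0<a<b$ with
$$\tau(a)\ne0,\qquad |\operatorname{Re}(\tau(b)/\tau(a))|\le1/2.$$

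Suppose first that $\tau(\mathcal G)\not\subset\mathbb R$. Positive elements with arbitrarily small $\tau$ would contradict Lemma 3, after passing to a diagonal sequence. So $\tau$ is an isomorphism onto a lattice, and a reduced basis works.

Suppose next that $\tau(\mathcal G)\subset\mathbb R$. If $\tau(q)=0$, the returns modulo $q$ form a discrete subgroup of $\mathbb R$, and we take its generator together with $q$.

If $\tau(q)\ne0$, consider the returns with the smallest positive and the largest negative value of $\tau$. They generate $\mathcal G$, because for returns $i,j$ with values of the same sign, $|i-j|$ is a return with a smaller value than the larger of the two. Call them $a<b$. Replace $b$ by $|b-ma|$ so that $|\tau(b)|\le|\tau(a)|/2$. If now $b<a$, exchange them and repeat. This stops, since $|\tau|\ge1$ on times below $q$. The claim follows.

Rescale so that $\tau(a)=1$, and enlarge $C_1,K_1,K$ if necessary. Any time $0<j<b$ with $f^j(0)$ bounded lies in $\mathcal G$, as one sees by reducing it modulo $q$. Writing $j=la+mb$, we have $|\tau(j)|\ge|l|/2$. So $(a,b)$ is a pair at every bounded sequence of points. Also $b\to\infty$, since $\mathcal G$ is not cyclic.

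*Step 4: two barriers.* Choose non-periodic points $z^\pm\to\pm100i$, flat below $2K$. Let $z$ be one of them and $\Lambda$ the closure of its orbit. Iterating Lemma 9 gives pairs $(q_{n-1},q_n)$ at $z$, starting with $(q_{-1},q_0)=(a,b)$. Denote their maps by $g_n,h_n$, and put $e_n=g_n(z)-z$.

By Lemma 9, the compact sets
$$\bigcup_{j<q_n}f^j\big(\overline D(z,5|e_n|)\big)$$
decrease with $n$. Hence they contain $\Lambda$. By (P3) for $n=0$, the set $\Lambda\cap D(z,K_1/2)$ lies within distance $8$ of the line through $z$ with direction $e_0-(a/b)e_1$. This line has slope less than $1/10$.

The set $\Lambda$ also contains a path from $z$ to $g_0(z)$ inside $D(z,6)$. To see this, join $z$ to $g_n(z)$ by one of the chains
$$z,\ h_nz,\ \dots,\ h_n^Nz=g_{n+2}(g_nz),\ g_nz\qquad\text{or}\qquad z,\ g_{n+2}z=h_n^Ng_nz,\ \dots,\ h_ng_nz,\ g_nz,$$
according to the sign in Lemma 9. Each link is the image of $\{z,g_{n+1}z\}$ or $\{z,g_{n+2}z\}$ under an iterate with derivative at most $1.05$. Refine the links repeatedly. A link of level $n$ has length $O(0.6^n)$, so the chains converge to the required path.

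Now pass to the quotient cylinder of $g_0$. There $h_0$ acts injectively, through the iterates $f^b$ and $f^{b\pm a}$. The two paths become essential loops. All their forward images stay within distance $15$ of the heights $\pm100$. So the forward images of a neighbourhood of $0$ stay between them, and by (F1) this neighbourhood lies in the Fatou set. This contradicts flatness. ∎

### Limits of iterates at a density point

Let $A_0$ be the union of $T$ and the Cantor set of (F2). Put
$$A_{m+1}=f^{-1}(A_m)\cup(X\setminus W),\qquad \Sigma_m=X\setminus A_m,\qquad d_m=\operatorname{dist}(\cdot,A_m).$$
The sets $A_m$ increase, and $d_m\to0$ uniformly on $J$. The map $f:\Sigma_{m+1}\to\Sigma_m$ is a covering over $\Sigma_m\setminus V$.

Choose $\iota>0$ so that balls of radius $\iota$ in $\Sigma_0$ are embedded and contain at most one singular value. Preimage components of such balls are simply connected. By induction, every $\Sigma_m$ has injectivity radius at least $\iota$. Hence $\rho_{\Sigma_m}\asymp1/d_m$ and $A_m$ is uniformly perfect, with constants independent of $m$.

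Let $N_{m,k}\le1$ be the hyperbolic norm of the derivative of $f^k:\Sigma_m\to\Sigma_{m-k}$. Let $u_n$ be the function of Lemma 2 for $\Sigma_n$ and $V$. By the Schwarz lemma and Lemma 2(2), for $j\le k\le m-n$,
$$N_{m,j}\ \ge\ N_{m,k}\ \ge\ N_{m,j}\exp\Big(-\sum_{j<i\le k}u_n\circ f^i\Big).\tag{2}$$
Let $\Theta_{n,k}(w)$ be the supremum of $N_{n+k,k}$ on $D(w,d_{n+k}(w)/2)$.

Fix a Lebesgue point $z\notin\bigcup A_m$ of $\mu$ with $|\mu(z)|=1$. For a small fixed $r_0$, put
$$\mathcal K_m=\{w:\ |w-z|\le\min(r_0,2d_m(w))\}.$$
Since $z$ is a density point of $J$, we have $\sup_{\mathcal K_m}d_m\to0$.

Given $m\to\infty$ and $w\in\mathcal K_m$, rescale so that $w=0$ and $d_m(w)=1$. Then $\mu$ converges to a constant on $\mathbb C$. The sets $\Sigma_m$ converge, in the sense of Carathéodory, to a domain $L\supset\mathbb D$ whose complement is unbounded and uniformly perfect. The maps $f^k:\Sigma_m\to\Sigma_{m-k}$ converge to a map $G$ from $L$ to the pointed limit of the targets.

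We call $G$ *inner* if it lifts to a non-constant inner function of the disc. In that case almost every Brownian path in the target lifts, for its whole lifetime, from any regular preimage of its starting point.

**Lemma 11.** *Let $\theta>0$ and $k\le m-n$. Assume one of the following:*

- *$n\to\infty$, and $\Theta_{n,i}(w)\ge\theta$ for all $i\le k$;*
- *$n$ and $k_0$ are fixed, $k=m-n$, and $\Theta_{n,i}(w)\ge\theta$ for $k_0\le i\le k$.*

*Given $K>1$, let $i_0$ be the last $i\le k$ with $d_{n+i}(w)\ge10K$, or $0$ if there is none.*

1. *Sum $u_n\circ f^i$ over the times $i_0<i\le k$ at which $f^i(w)$ has $\Sigma_n$-distance more than $R$ from $V$. As $R\to\infty$, this sum is $O(e^{-R})$ on compact subsets of $L$.*
2. *The limit $G$ of $f^k:\Sigma_m\to\Sigma_{m-k}$ is inner.*

*Proof.* For $i_0<i\le k$ we have $1\le d_{n+i}(w)\le10K$. So the maps $f^i:\Sigma_m\to\Sigma_n$ have limits in a compact family of non-constant maps.

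A unit ball of $\Sigma_n$ contains boundedly many of the points $f^i(w)$. Otherwise two times $i<j$ would give the same limit. Then $f^{j-i}$ would tend to the identity on flat discs, contrary to Proposition 10. Statement 1 now follows from Lemma 2(3), since a hyperbolic disc of radius $d$ has area $O(e^d)$.

Call a limit $G_\tau$ of the maps $f^i:\Sigma_m\to\Sigma_n$, $i_0<i\le k$, a *sheet* if $f^i(w)$ stays at bounded distance from some $v\in V\setminus A_n$. Its target is the limit $\Sigma^v$ of $\Sigma_n$, rescaled at $v$. There are countably many sheets. If $n$ is fixed there are none, by (B).

Each sheet is univalent, with derivative of definite size, on a disc $C_\tau\subset\mathbb D_{1/2}$ of definite radius and on its double. The images $G_\tau(C_\tau)$ have bounded overlap. By (A), transitions between sheets are real-affine.

Let $L_K$ be the component of $L\cap\mathbb D_K$ containing $0$. Let $\gamma$ be its Green function, averaged over poles in $\mathbb D_{1/2}$.

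**Claim.** *The sum $\sum_\tau\sum_{G_\tau(x)=y}\gamma(x)$ is bounded for almost every $y\in\Sigma^v$, uniformly in $y$.*

*Proof of the claim.* By Harnack's inequality, $\gamma(x)$ is at most a constant times the expected time that Brownian motion from $x$ in $L_K$ spends in $C_\tau$.

Run hyperbolic Brownian motion from $y$. Call a time *good* if the path up to that time lifts, by some sheet, to a path in $L_K$ ending in $C_\tau$. The number of such lifts is bounded. So it suffices to bound the expected measure of the set of good times. By the Markov property we may assume that $y\in G_{\tau_0}(\overline{C_{\tau_0}})$ for some $\tau_0$.

Continue $G_{\tau_0}^{-1}$ along the path, using the real-affine transitions, for as long as the path lifts to some sheet. After a change of time and a translation, this gives a planar Brownian motion $\beta$ starting at $0$. Every lift is an affine image of $\beta$.

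At a good time, let $\lambda$ be the scale of the affine map from the lift to $\beta$. Then $\operatorname{diam}\beta[0,s]\le2K\lambda$, and hyperbolic time satisfies $dt\le C\lambda^{-2}ds$. While $\beta$ stays near $0$ we also have $dt\le C\,ds$. So the good times have measure at most
$$C\int_0^{s_*}\frac{ds}{\max(1,\operatorname{diam}\beta[0,s])^2},$$
where $s_*$ is the time after which no lift exists. Each scale reached before $s_*$ contributes a bounded amount to the expectation. It therefore suffices to show that, for large $r$, all lifts end with definite conditional probability between the radii $r$ and $4r$.

With definite probability, $\beta$ makes a loop around $\mathbb D_r$ inside $\mathbb D_{2r}$. Suppose a sheet contains the path up to this moment. Since $n\to\infty$, all intermediate images of the loop are small and close to $J$. By Lemma 1, the sheet extends inside the loop. In the coordinate $\beta$, this is a map $\Psi$ from $\mathbb D_r$ to the plane containing $\Sigma^v$. It continues the initial germ, so it does not depend on the sheet.

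Consider the $\Psi$-preimage of $\lim A_n$. Inside $\mathbb D_r$ it coincides with an affine copy of $\lim A_{n+i}$, which is uniformly perfect and unbounded. By the Schwarz lemma it has a point at bounded distance from $0$. So $\beta$ next hits it, with definite probability, before reaching radius $4r$. No lift survives this. The claim is proved.

Let $u$ denote the limit of $u_n$ on each $\Sigma^v$. Start Brownian motion $B$ uniformly in $\mathbb D_{1/2}$. Let $t_j$ be its exit times from an exhaustion of $L_K$. Green's formula, Lemma 2(1), statement 1 and the claim give
$$\sup_j\ \mathbb E\sum_\tau u\big(G_\tau(B_{t_j})\big)<\infty .$$

The map $f^{i_0}$ has bounded valence on $\mathbb D_{4K}$. So, by Koebe, $\lim N_{m,i_0}$ is bounded below near all but finitely many points of $\partial L\cap\mathbb D_K$. By (2), statement 1 and Fatou's lemma, the hyperbolic derivative of $G$ does not tend to $0$ along almost every path that leaves $L$ inside $\mathbb D_K$.

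This holds for every $K$. But along almost every path on which the lift of $G$ converges inside the disc, the hyperbolic derivative does tend to $0$. Hence $G$ is inner. ∎

**Lemma 12.** *An inner limit $G:L\to\Sigma$ is a covering over the complement of a finite set $Q$. Over a small disc about a point of $Q$, each preimage component is either a branched double cover or a universal cover of the punctured disc. In the second case the component contains a half-plane, deep in which $G$ tends to that point.*

*Proof.* Let $G(x)=G(x')$ at regular points. By (A), the local transition $g$ with $g(x)=x'$ is real-affine. Almost every Brownian path in $L$ from $x$ has an image that lifts from $x'$, and the lift is its image under $g$. Since $\mathbb C\setminus L$ is nowhere locally polar, $g(L)\subset L$. By symmetry $g(L)=L$.

So $G$ embeds $L/\Gamma$ into $\Sigma$, where $\Gamma$ is a discontinuous group of real-affine maps. By Frostman's theorem the complement of the image is polar.

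Such a group either consists of maps $\pm w+b$, or fixes a point and is virtually cyclic. In all cases, the quotient of its domain of discontinuity is a compact surface with at most two punctures. It has finitely many branch points, all of order two.

The inverse of the embedding extends across the polar set. By uniform perfectness, it can send that set only to punctures coming from a cyclic group of translations. ∎

**Lemma 13.** *Let $m=n+k$. Suppose that the limit $G:L\to\Sigma$ of $f^{k-1}:\Sigma_m\to\Sigma_{n+1}$ is inner, and that $\Theta_{n,k}(w)\to0$. Then $L$ contains a half-plane.*

*Proof.* By (2), $f^k$ tends to a point $v\in V$ in the metric of $\Sigma_n$. Take the ball of radius $\iota$ about $v$, and let $Y$ be the component of its preimage that contains $f^{k-1}(w)$. The limit of $Y$ is simply connected and contains $G(L)$. By Lemma 12 it equals $\Sigma$.

The map $f|_Y$ is the quotient by a cyclic elliptic or parabolic group. Its limit is constant, so the generator tends to the identity. The groups therefore converge to an elliptic or parabolic flow on $\Sigma$. By (A), this flow is the image of a real-affine flow.

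The latter commutes with $\Gamma$, so the points of $Q$ are fixed and the flow lifts to $L$. A branch point would give a fixed point with real multiplier, which is impossible. So either $Q$ contains a puncture, and Lemma 12 gives a half-plane, or $G$ is an isomorphism. In the second case $L$ is a half-plane, a strip or a sector. On a strip or sector the flow would be hyperbolic. ∎

**Proposition 14.** *There are $\theta>0$ and $k_0$ such that $\Theta_{0,k}\ge\theta$ on $\mathcal K_k$ for all $k\ge k_0$.*

*Proof.* Given $n,k,\theta$, put $m=n+k$. Call $w\in\mathcal K_m$ *bad* if $\Theta_{n,k}(w)<\theta$. Call it *extremal* if, in addition, $d_m(w)$ is at least half the supremum of $d_m$ over the bad points. We use the following observation.

$(*)$ *At extremal points, $L$ contains no half-plane deep in which $\lim N_{m,k}$ tends to $0$.*

Indeed, distant points on the axis of such a half-plane would be bad points of $\mathcal K_m$ with large $d_m$.

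*Step 1: the analogous statement holds for some $n$.* Suppose not. Fix a small $\theta$ and let $n\to\infty$. Take the first $k$ that has a bad point, and an extremal $w$.

By Lemma 11, the limit of $f^{k-1}$ is inner. By Lemma 13 and $(*)$, $\Theta_{n,k}(w)\not\to0$. So Lemma 11 applies up to time $k$, with a smaller constant.

Choose $K$ large in terms of $\theta$, and then $R$ large. Let $j\le k$ be the last time at which one of the following holds:

- $j=0$;
- $d_{n+j}(w)\ge10K$;
- $f^j(w)$ is within $\Sigma_n$-distance $R$ of $V$.

By (2) and Lemma 11(1),
$$N_{m,j}\le3\theta\quad\text{on }\mathbb D_{1/2}.\tag{3}$$
This excludes $j=0$.

Suppose $d_{n+j}(w)\ge10K$. Then $j<k$, so $\Theta_{n,j}(w)\ge\theta$. At the scale $d_{n+j}(w)$, the limit of $f^j$ lies in a compact family of non-constant maps that depends only on $\theta$. By (A), these maps have only simple critical points. So for large $K$, the map $f^j$ is at most two-to-one on $\mathbb D_{10}$. It sends a point of the unit circle into $A_{m-j}$. By compactness of normalized two-valent maps, $\sup_{\mathbb D_{1/2}}N_{m,j}$ is bounded below independently of $\theta$. This contradicts (3).

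Hence $f^j(w)$ is within distance $R$ of some $v\in V$, and $d_{n+j}(w)<10K$. By Lemma 11, the limit of $f^j:\Sigma_{n+j}\to\Sigma_n$ is an inner map to $\Sigma^v$. Let $Q_v$ be its set from Lemma 12.

This set does not depend on $\theta$. Indeed, $\Sigma^v$ does not depend on $\theta$. By (A), any two such limits induce the same real-affine structure on it, and $Q_v$ is the set of singularities of that structure.

The limit $G$ of $f^j:\Sigma_m\to\Sigma_{m-j}$ is the restriction of this map to a component of the preimage of a subdomain of $\Sigma^v$. So it is also a covering off $Q_v$. Its hyperbolic derivative is at least $\tanh(d/2)$, where $d$ is the distance from the image point to $Q_v$ in that subdomain. By (3), $G(\mathbb D_{1/2})$ lies within $O(\theta)$ of one point of $Q_v$.

Take an embedded ball about that point, of radius independent of $\theta$, containing no other point of $Q_v$. Consider its preimage component containing $\mathbb D_{1/2}$. If this were a double cover, $\mathbb D_{1/2}$ would have hyperbolic diameter $O(\sqrt\theta)$ in it. That is impossible by Koebe, since the component is simply connected and omits a point of the unit circle. So it is a universal cover of the punctured ball, which contradicts $(*)$.

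*Step 2: from $n+1$ to $n$.* Suppose the statement holds at level $n+1$ with constant $2\theta$. Suppose there are bad points at level $n$ for arbitrarily large $k$, and choose them extremal.

By Lemmas 11 and 13 and $(*)$, the limit of $f^k$ is not constant. By (B), $d_n(f^kw)\to0$. So the $\Sigma_n$-distance from $f^k(w)$ to $V\setminus A_n$ tends to infinity. Then (2) gives $\lim\Theta_{n,k}(w)\ge2\theta$, a contradiction. Descending to $n=0$ proves the proposition. ∎

We can now finish the proof of Theorem A. Proposition 14 and (B) give $d_0(f^kz)\to0$. Since the orbit of $z$ lies in $J$, it converges to the hyperbolic Cantor set. By expansion, discs of a fixed radius about $f^k(z)$ pull back univalently to neighbourhoods shrinking to $z$. This contradicts (B), and Theorem A is proved. ∎

## Proof of Theorem B

Let $s=\#S(g)$. The singular values, together with the values at two generic points, are local coordinates on $M_g$. So $\dim M_g=s+2$, while conformal conjugacy classes have dimension at most $2$.

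By [ABF], the parameters near which the Julia set moves holomorphically, compatibly with the dynamics, are open and dense in every natural family of finite type meromorphic functions. Let $f$ be such a parameter. It has no wandering or Baker domains [Be].

**Lemma 15.** *The function $f$ has no Herman rings.*

For rational maps this is due to Mañé. We use a fixed point of the Ruelle operator, as in [Mak] and [Le].

*Proof.* Take a cycle of invariant circles in Herman rings, with linearizing coordinate $\zeta$. For a continuous vector field $Y$, let $\nu(Y)$ be the integral over these circles of the contraction of $d\zeta^2/\zeta^2$ with $Y$. Then $\nu\ne0$ and $\nu(f^*Y)=\nu(Y)$.

The motion of $J$ has a unique local extension to the rings with harmonic Beltrami coefficient [BR]. By uniqueness, this extension respects the dynamics. So for every tangent vector $\dot f$ to $M_g$, the field $\dot f/f'$ has the form $f^*Y_0-Y_0$ on the rings. Hence $\nu(\dot f/f')=0$.

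Every smooth field $Y$ gives a tangent vector with $\dot f/f'=f^*Y-Y_1$, where $\bar\partial Y_1=f^*\bar\partial Y$ and $Y_1(\infty)=0$. Thus $\nu(Y)=\nu(Y_1)$. Taking $Y_1=0$ shows that $\nu$ vanishes on holomorphic fields. So $\nu(Y)=\int\phi\,\bar\partial Y$ for an integrable quadratic differential $\phi$, holomorphic off the circles, and $f_*\phi=\phi$.

Then $|\phi|$ is a finite invariant measure, as in [Mak, Lemma 13]. So $\phi$ vanishes on the strictly preperiodic preimages of the rings. These meet every component of the complement of the circles. Hence $\phi=0$, a contradiction. ∎

After a small change of $f$, the Koenigs, Böttcher, Fatou and Siegel coordinates of its periodic Fatou components depend holomorphically on the parameter. In each attracting basin with non-zero multiplier, and in each parabolic basin, normalize the coordinate by one singular orbit.

Now require that the attracting multipliers, and the coordinates of the remaining singular orbits in the Fatou set, stay constant. This is at most one equation for each singular value in the Fatou set, and one fewer if there is a parabolic basin.

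Suppose $f$ is not hyperbolic. The boundary of a Siegel disc lies in the postsingular set, so $f$ has a singular value in $J$ or a parabolic basin. Thus there are at most $s-1$ equations. Their solution set contains a holomorphic disc through $f$ that is not inside a conjugacy class.

Over this disc, the coordinates define a holomorphic motion that is conformal in $z$ and follows the singular orbits. It therefore pulls back to the whole Fatou set. Together with the motion of $J$ and the $\lambda$-lemma, it gives quasiconformal conjugacies that are conformal on the Fatou set. By Theorem A they are conformal everywhere, a contradiction.

In the family $\lambda\tan z$ there are no Herman rings [KK], and the two singular orbits are symmetric. So at a stable non-hyperbolic parameter no equation is needed, and all nearby maps are conformally conjugate. This is impossible, since the fixed point $0$ has multiplier $\lambda$. Theorem B is proved. ∎
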